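# Twisted conjugacy and virtual solvability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated subgroup of a linear group, a mapping class group, a surface braid group, $\mathrm{Out}(F_n)$, or the automorphism group of a variety in characteristic zero either is virtually solvable or has property $R_\infty$. We also prove that every non-abelian Artin group has $R_\infty$. Fel'shtyn and Troitsky conjectured the same alternative for all finitely generated residually finite groups. We disprove this conjecture, and also the twisted Burnside–Frobenius conjecture for such groups.

## 1. Introduction

Let $\varphi$ be an automorphism of a group $G$. The *twisted conjugacy classes* of $\varphi$ are the orbits of the action $g\cdot x=gx\varphi(g)^{-1}$. Their number is denoted $R(\varphi)$ or $R(\varphi,G)$. The group has *property $R_\infty$* if $R(\varphi)=\infty$ for every automorphism $\varphi$.

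### Previous results

Fel'shtyn and Gonçalves, partly with Dahmani, proved $R_\infty$ for $\mathrm{Sp}(2n,\mathbb Z)$, for mapping class groups, and for braid groups of the disk and sphere, with a few small exceptions [FG]. The property is also known for:

- non-elementary hyperbolic groups [LL] and finitely generated groups with infinitely many ends [FIMSW];
- irreducible lattices in semisimple Lie groups [MS];
- pure braid groups and families of surface braid groups [DGO1, DGO2];
- several families of Artin groups, including the non-abelian right-angled ones [Wit] and the large-type free-of-infinity ones [SV, So]. The paper [So] lists the known cases.

Three general conjectures concern a finitely generated residually finite group $G$ with an automorphism $\varphi$ such that $R(\varphi)<\infty$.

- **(R)** $G$ is virtually solvable [FT2].
- **(NA)** $G$ is amenable [SV].
- **(TBFT$_f$)** $R(\varphi)$ equals the number of classes of finite-dimensional irreducible unitary representations $\rho$ with $\rho\circ\varphi\cong\rho$.

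The last two were announced as theorems in the preprint [FT1], but have since been treated as open; see [DLS, So, Tr2]. Troitsky proved the conclusion of (R) for residually finite groups of finite upper rank, and (TBFT$_f$) for those of finite Prüfer rank [Tr2]. He also found an infinitely generated residually finite counterexample to (TBFT$_f$) [Tr1].

### New results

A *variety* is an integral separated scheme of finite type over a field.

**Theorem A.** *Let $G$ be a finitely generated group. Suppose that a finite-index subgroup of $G$ has a homomorphism, whose image is not virtually solvable, to either*

1. *$\mathrm{GL}_n(k)$, for an arbitrary field $k$, or*
2. *$\mathrm{Aut}(X)$, for a variety $X$ over a field of characteristic zero.*

*Then $G$ has property $R_\infty$.*

**Corollary B.** *Let $S$ be a compact connected orientable surface with finitely many, possibly zero, marked points. Every finitely generated subgroup of*
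$$\mathrm{GL}_n(k),\quad \mathrm{Mod}(S),\quad B_n(S),\quad \mathrm{Aut}(F_n),\quad \mathrm{Out}(F_n)\quad\text{or}\quad \mathrm{Aut}(X)$$
*that is not virtually solvable has $R_\infty$. So does every non-abelian Artin group of finite rank. So does every finitely generated group that is commensurable with, or maps onto, one of these groups.*

Thus the theorem of [FG] extends to all finitely generated subgroups that are not virtually solvable, and (R) and (NA) hold for subgroups of all the displayed groups. No knowledge of automorphism groups is needed. Finite generation cannot be dropped, since the free group of countably infinite rank does not have $R_\infty$ [DG].

For residually finite groups in general, all three conjectures are false.

**Theorem C.** *There is a finitely generated residually finite group that contains a non-abelian free subgroup and has an automorphism $\Phi$ with $R(\Phi)=1$.*

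**Theorem D.** *There is a 3-generated residually finite solvable group with an automorphism $\varphi$ such that $R(\varphi)=4$, while $\varphi$ fixes exactly two classes of finite-dimensional irreducible unitary representations.*

We do not claim that these examples are finitely presented.

Apart from standard facts, the proof of Theorem A uses two published theorems. The first depends on the classification of finite simple groups.

**Theorem (Guralnick–Navarro [GN]).** *Let $N$ be a normal subgroup of a finite group $Q$. If all elements of some coset $Nx$ are conjugate in $Q$, then $N$ is solvable.*

**Theorem (Makarenko–Khukhro [MK]).** *If a Lie algebra over a field has an automorphism of finite order whose fixed subalgebra is finite-dimensional, then it has a solvable ideal of finite codimension.*

## 2. Finite quotients and linear groups

We use the same letter for an automorphism and the automorphisms it induces. Our commutator convention is $[g,h]=ghg^{-1}h^{-1}$. The following lemma is standard; the bound in (d) is due to Jabara [Ja].

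**Lemma 2.1.** *Let $N\trianglelefteq G$ with $\varphi(N)=N$.*

*(a) $R(\varphi,G/N)\le R(\varphi,G)$. If these numbers are equal and finite, then $N$ lies in the twisted class of $1$.*

*(b) $R(\varphi,N)\le [G:N]\,R(\varphi,G)$.*

*(c) If $R(\varphi,N)=R(\varphi,G/N)=1$, then $R(\varphi,G)=1$.*

*(d) Let $G$ be finite. Then $R(\varphi)=1$ if and only if $\mathrm{Fix}(\varphi)=1$. In general, $|\mathrm{Fix}(\varphi)|$ is bounded in terms of $R(\varphi)$ alone.*

*Proof.* The projection to $G/N$ induces a surjection on twisted classes, which gives (a). Each $G$-orbit splits into at most $[G:N]$ orbits of $N$, which gives (b). In (c), every element is twisted conjugate to an element of $N$, and hence to $1$.

For (d), the stabilizer orders $s_1,\dots,s_r$ of the classes satisfy $\sum 1/s_i=1$, and one of them is $|\mathrm{Fix}(\varphi)|$. By Landau's observation, for each $r$ this equation has finitely many solutions in positive integers. ∎

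Recall that in a finitely generated group, every finite-index subgroup contains a characteristic subgroup of finite index.

**Proposition 2.2.** *If $G$ is finitely generated and $R(\varphi)<\infty$, then $G$ has a finite-index subgroup $K$ such that every finite quotient of every finite-index subgroup of $K$ is solvable.*

*Proof.* By Lemma 2.1(a), we can choose a characteristic finite-index subgroup $K$ for which $R(\varphi,G/K)$ is maximal. Let $L\le K$ be characteristic and of finite index in $G$. It suffices to show that $K/L$ is solvable.

By maximality, $R(\varphi,G/L)=R(\varphi,G/K)$. Hence every element of $K/L$ has the form $g\varphi(g)^{-1}$ with $g\in G/L$. Regard $\varphi$ as an element of $\mathrm{Aut}(G/L)$. In the finite group $(G/L)\rtimes\langle\varphi\rangle$ we have
$$g\varphi(g)^{-1}\cdot\varphi=g\varphi g^{-1}.$$
So all elements of the coset $(K/L)\varphi$ are conjugate, and the Guralnick–Navarro theorem applies. ∎

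*Proof of Theorem A(1).* Suppose $R(\varphi)<\infty$, and let $\rho:G_0\to \mathrm{GL}_n(k)$ be defined on a finite-index subgroup. By Proposition 2.2, after shrinking $G_0$ we may assume that all its finite quotients are solvable.

We conclude by Mal'cev's classical argument. The image lies in $\mathrm{GL}_n(\mathcal O)$ for a finitely generated domain $\mathcal O$. The maximal ideals $\mathfrak m$ of $\mathcal O$ have finite index and zero intersection. The image of $G_0$ in each $\mathrm{GL}_n(\mathcal O/\mathfrak m)$ is solvable, and by Zassenhaus's theorem its derived length is bounded in terms of $n$. Therefore $\rho(G_0)$ is solvable. ∎

## 3. Automorphisms of varieties

A *$p$-adic algebra* will mean a unital associative $\mathbb Z_p$-algebra $A$ with no $p$-torsion such that $A=\varprojlim A/p^kA$. It may have infinite rank. For $p\ge5$, the maps $\exp$ and $\log$ are inverse bijections between $pA$ and the group $1+pA$.

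**Proposition 3.1.** *Let $G$ be finitely generated with $R(\varphi)<\infty$, and let $A$ be a $p$-adic algebra with $p\ge5$. Every homomorphism $\rho$ from a finite-index subgroup $G_0\le G$ to $1+pA$ has virtually solvable image.*

*Proof.* We may assume that $G_0$ is characteristic, so $R(\varphi,G_0)<\infty$ by Lemma 2.1(b). Replace $A$ by the product $A^{\mathbb Z}$, and $\rho$ by
$$g\mapsto(\rho(\varphi^i g))_{i\in\mathbb Z}.$$
The new image $H$ maps onto the old one. The shift of $A^{\mathbb Z}$ preserves $H$ and induces $\varphi$ on it.

We may therefore assume that $H\le1+pA$ is finitely generated, that $\varphi$ is an automorphism of $A$ with $\varphi(H)=H$, and that $R(\varphi,H)<\infty$. We must show that $H$ is virtually solvable.

**Step 1: an invariant Lie algebra.** Let $\exp(px_1),\dots,\exp(px_d)$ generate $H$. Let $L\subset A$ be the set of all sums $\sum_{k\ge0}p^kw_k$, where each $w_k$ lies in the Lie ring generated by the $x_i$.

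Then $L$ is a torsion-free Lie $\mathbb Z_p$-algebra. Rearranging double series shows that it is complete in its own $p$-adic topology, and it is separated because $p^kL\subset p^kA$. We use this topology from now on. The Lie algebra $\bar L=L/pL$ is generated by the images of the $x_i$.

The degree $n$ term of the Baker–Campbell–Hausdorff series $x*y$ is a Lie polynomial whose coefficients have $p$-adic valuation at least $-(n-1)/(p-1)$ [Bo, Ch. II, §8]. Hence $(pL,*)$ is a group, and $\log$ identifies $H$ with a subgroup of it. The $p$-th power of $x$ in this group is $px$. For $x\in p^iL$ and $y\in p^jL$ with $i,j\ge1$, the same estimate and the formula $x*y*(-x)=e^{\mathrm{ad}\,x}y$ give
$$x*y\equiv x+y \pmod{p^{i+j}L},\qquad x*y*(-x)*(-y)\equiv[x,y]\pmod{p^{i+j+1}L}.\tag{1}$$
Here $[x,y]$ is the Lie bracket.

Since $\varphi^{\pm1}$ preserves $H$, we have $\varphi^{\pm1}(x_i)\in L$. Thus $\varphi$ is an automorphism of $L$.

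**Step 2: $\varphi$ has finitely many fixed points on $\bar L$.** Put $H_k=H\cap p^kL$ for $k\ge1$. These are $\varphi$-invariant normal subgroups of $H$. By (1), the map $x\mapsto p^{-k}x \bmod pL$ identifies $H_k/H_{k+1}$ equivariantly with a subspace $V_k\subset\bar L$. Since $H$ is finitely generated, induction shows that all $H/H_k$ and all $V_k$ are finite.

Taking $p$-th powers and commutators gives
$$V_k\subset V_{k+1},\qquad [V_i,V_j]\subset V_{i+j}.$$
Since $V_1$ generates $\bar L$, it follows that $\bar L=\bigcup_kV_k$. By Lemma 2.1(a,d) applied to $H/H_{k+1}$, the number of fixed points of $\varphi$ on $V_k$ is bounded independently of $k$. So the fixed space $\bar L^\varphi$ is finite.

**Step 3: an automorphism of finite order.** The finite invariant set $V_1$ generates $\bar L$, so $\varphi$ has finite order on $\bar L$. Write this order as $np^a$ with $p\nmid n$. Then
$$\varphi^{np^{a+j}}\equiv1\pmod{p^{j+1}\mathrm{End}(L)}\qquad(j\ge0).$$
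Choose positive integers $e_j$ with $e_j\equiv1\pmod n$ and $e_j\equiv0\pmod{p^{a+j}}$. The maps $\varphi^{e_j}$ converge to a Lie automorphism $\sigma$ of $L$. It satisfies $\sigma^n=1$ and acts on $\bar L$ as $\varphi^{e_0}$.

We have $\gcd(e_0,np^a)=p^a$. Hence $(\varphi-1)^{p^a}=\varphi^{p^a}-1=0$ on $\bar L^\sigma$, and so
$$\dim\bar L^\sigma\le p^a\dim\bar L^\varphi<\infty.$$
The module $L^\sigma$ is $p$-adically complete, and $L^\sigma/pL^\sigma$ embeds in $\bar L^\sigma$. Thus $L^\sigma$ has finite rank over $\mathbb Z_p$.

**Step 4: conclusion.** Apply the Makarenko–Khukhro theorem to $\sigma$ acting on the Banach Lie algebra $\mathfrak L=L[1/p]$. We obtain a solvable ideal $J$ of finite codimension. Its closure is also solvable, so we may take $J$ closed.

The group $H$ acts on the finite-dimensional space $\mathfrak L/J$ by $x\mapsto e^{\mathrm{ad}\,x}$. By Theorem A(1), the image is virtually solvable. Taking logarithms shows that the kernel lies in $pL\cap Z$, where $Z$ is the preimage of the centre of $\mathfrak L/J$.

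The ideal $Z$ is closed and solvable. Put $Z_0=Z$ and $Z_{i+1}=\overline{[Z_i,Z_i]}$. This series reaches $0$, and group commutators of elements of $pL\cap Z_i$ lie in $pL\cap Z_{i+1}$. So the kernel is solvable, and $H$ is virtually solvable. ∎

The next lemma is a variant of the $p$-adic method of Bass–Lubotzky [BL] and Cantat–Xie [CX].

**Lemma 3.2.** *Let $X$ be a variety in characteristic zero and let $\Gamma\le\mathrm{Aut}(X)$ be finitely generated. Then a finite-index subgroup of $\Gamma$ embeds in $1+pA$ for some $p\ge5$ and some $p$-adic algebra $A$.*

*Proof.* Spread out $X$, the generators of $\Gamma$ and their inverses over a finitely generated subring of the ground field. After inverting one element of this subring, we may assume the model is flat. Then $\Gamma$ acts faithfully on an integral separated scheme $\mathcal X$ of finite type over $\mathbb Z$, whose function field has characteristic zero.

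Let $\mathrm{Spec}\,\mathcal O_0$ be a non-empty affine open subset of $\mathcal X$. By Cassels' theorem [Ca], a finitely generated domain of characteristic zero embeds in $\mathbb Z_p$ for infinitely many $p$. Fix an embedding $\mathcal O_0\subset\mathbb Z_p$ with $p\ge5$. It defines a point of $\mathcal X(\mathbb F_p)$ whose local ring $(\mathcal O,\mathfrak m)$ satisfies $\mathcal O\subset\mathbb Z_p$ and $\mathfrak m\subset p\mathbb Z_p$.

Both $\mathcal X(\mathbb F_p)$ and $\mathcal O/\mathfrak m^2$ are finite. So a finite-index subgroup $\Gamma_0$ fixes this point and acts trivially on $\mathcal O/\mathfrak m^2$. It acts faithfully on the ring
$$M=\mathcal O[p^{-1}\mathfrak m]\subset\mathbb Z_p,$$
whose fraction field is the function field of $\mathcal X$.

For $\gamma\in\Gamma_0$ and $f\in\mathcal O$, we have $\gamma f-f\in\mathfrak m^2\subset p^2M$. Thus $\gamma$ fixes the ring generators of $M$ modulo $pM$, and so $\gamma\in1+p\,\mathrm{End}_{\mathbb Z}(M)$. The ring $\mathrm{End}_{\mathbb Z}(M)$ is torsion-free and $p$-adically separated, because $M$ is. Take $A$ to be its $p$-adic completion. ∎

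Proposition 3.1 and Lemma 3.2 prove Theorem A(2).

### Proof of Corollary B

The hypothesis of Theorem A passes to commensurable groups, and to finitely generated groups mapping onto a given one. So it suffices to check that hypothesis. For the displayed groups, it is enough to map a finite-index subgroup to one of the targets in Theorem A with virtually solvable kernel.

*Mapping class groups.* We use standard facts from [FM]. Gluing one-holed tori to the boundary components reduces us to a surface without boundary, whose marked points we treat as punctures. If $\chi(S)\ge0$, the group is finite or $\mathrm{SL}_2(\mathbb Z)$.

Otherwise, the lifts to $\mathrm{SL}_2(\mathbb R)$ of hyperbolic holonomies form finitely many copies of Teichmüller space, which $\mathrm{Mod}(S)$ permutes. Fix one copy, and let $\mathcal T$ be the $\mathbb Q$-algebra of functions on it generated by the traces of elements of $\pi_1(S)$. It is finitely generated by the Vogt–Fricke trace identities. It is a domain because it consists of real analytic functions on a connected manifold.

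The stabilizer of the chosen copy acts on the variety $\mathrm{Spec}\,\mathcal T$. The kernel preserves all length functions, so it acts trivially on Teichmüller space and is finite.

*Surface braid groups.* By the Birman exact sequence, $B_n(S)$ maps to the mapping class group of $S$ with $n$ further marked points. The kernel is a quotient of the fundamental group of a topological group, so it is abelian.

*Automorphisms of free groups.* The trace functions on $\mathrm{Hom}(F_n,\mathrm{SL}_2(\mathbb C))$ likewise generate a finitely generated domain. For $n\ge3$, the group $\mathrm{Out}(F_n)$ acts faithfully on it [Ho]. Also $\mathrm{Out}(F_2)=\mathrm{GL}_2(\mathbb Z)$, and $\mathrm{Aut}(F_n)$ embeds in $\mathrm{Out}(F_{n+1})$.

*Artin groups.* We use a specialization of the generalized Burau representation. Let $(m_{st})$ be the Coxeter matrix, and put $c_{st}=2\cos(\pi/m_{st})$. On the complex vector space with basis $(e_s)$, define
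$$s(e_s)=e_s,\qquad s(e_t)=e_t+\mathrm i\,c_{st}e_s\quad(t\ne s).$$
If $m_{st}=2$, then $s$ and $t$ commute. Otherwise put $m=m_{st}$ and $c=c_{st}\neq0$. The plane $\langle e_s,e_t\rangle$ has a complement fixed pointwise by $s$ and $t$. On the plane they act by
$$a=\begin{pmatrix}1&\mathrm ic\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\ \mathrm ic&1\end{pmatrix}.$$

For finite $m$, the matrix $-ab$ has eigenvalues $e^{\pm2\pi \mathrm i/m}$. If $m=2r$, then $(ab)^r$ is scalar, so it equals $(ba)^r$. If $m=2r+1$, then Cayley–Hamilton shows that $(ab)^r$ is a scalar multiple of $ab+c^2-1$. The identity $aba-bab=(1-c^2)(a-b)$ then gives $(ab)^ra=b(ab)^r$. So the Artin relations hold.

If the Artin group is non-abelian, then some $m_{st}\ge3$. High powers of the corresponding $a$ and $b$ generate a free group by ping-pong, and Theorem A(1) applies. ∎

## 4. Proof of Theorem C

Let $\lambda>1$ be the real root of $x^7-x-1$, and put $B=\mathbb Z[\lambda]$. The additive group of $B$ is finitely generated, and
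$$\lambda(\lambda^6-1)=1.\tag{2}$$

We first construct a countable group with one twisted class that contains a free group and is generated by images of $B$. We then pass to a finitely generated group.

### 4.1. Unipotent groups

For each $c\ge1$, choose a finite field quotient $\pi_c:B\to K_c$ that does not kill the non-zero element $c!\prod_{n=1}^c(\lambda^{6n}-1)$. In particular, $\mathrm{char}\,K_c>c$.

Let $V=V_0\oplus\dots\oplus V_c$ be a graded $K_c$-vector space in which each $V_i$ has a fixed countably infinite basis. Let $\mathcal N_n$ be the space of matrices with finitely many non-zero entries that raise degree by exactly $n$. Put
$$\mathcal N=\mathcal N_1\oplus\dots\oplus\mathcal N_c,\qquad U_c=1+\mathcal N.$$

The group $U_c$ is locally finite. Multiplying $\mathcal N_n$ by $\pi_c(\lambda)^n$ defines an automorphism $\psi$ of $U_c$ of finite order. By the choice of $K_c$, neither $\psi$ nor $\psi^6$ has a non-trivial fixed point. Since $U_c$ is a union of finite invariant subgroups, Lemma 2.1(d) gives
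$$R(\psi,U_c)=R(\psi^6,U_c)=1.\tag{3}$$

Call the elements $\exp x$ with $x\in\mathcal N_1$ *horizontal*. The point of the next lemma is that the bound does not depend on $c$. Its proof combines Whitehead's lemma with an Eilenberg swindle.

**Lemma 4.1.** *Every element of $U_c$ is a product of $73$ horizontal elements.*

*Proof.* A *block* is the span of finitely many basis vectors. Linear maps between blocks are extended by zero on the other basis vectors. For a block $E$, let $Et^j$ denote a copy of $E$ with degrees raised by $j$, in which vectors of degree greater than $c$ are set to zero. Each $V_i$ is infinite-dimensional, so these copies can be realized as blocks disjoint from each other and from all blocks already in use.

(i) *If $a\in\mathcal N$ is a map from a block $E$ to a disjoint block $E'$, then $1+a$ is a product of $9$ horizontal elements.*

Write $a=\sum a_n$ with $a_n\in\mathcal N_n$. Put $Y=\bigoplus_{j=1}^cEt^j$. Define degree one maps $v:E\to Y$, $T:Y\to Y$ and $u:Y\to E'$ by
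$$v(e)=et,\qquad T(et^j)=et^{j+1},\qquad u(et^j)=(j-1)!\,a_{j+1}(e).$$
Put $v'=\exp(T)v$. Then $uv'=a-a_1$, and
$$1+v'=\exp(T)\exp(v)\exp(-T),\qquad [1+u,1+v']=1+uv'.$$
Therefore $1+a=\exp(a_1)\,[\exp u,\,1+v']$, which has $1+8$ horizontal factors.

Now let $h=1+a$, where $a:E\to E$ lies in $\mathcal N_2\oplus\dots\oplus\mathcal N_c$. Let $h^{(j)}\in U_c$ act on $Et^j$ by $et^j\mapsto h(e)t^j$ and fix the other basis vectors. Put $h^{(0)}=h$.

(ii) *The element $h\,(h^{(1)})^{-1}$ is a product of $36$ horizontal elements.*

Define $x:Et\to E$ and $y:E\to Et$ by $x(et)=a(e)$ and $y(e)=et$. Both lie in $\mathcal N$. We have $1+xy=h$ and $1+yx=h^{(1)}$. On $E\oplus Et$,
$$\begin{pmatrix}h&0\\0&(h^{(1)})^{-1}\end{pmatrix}=\begin{pmatrix}1&0\\-yh^{-1}&1\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}1&-h^{-1}x\\0&1\end{pmatrix}.$$
Apply (i) to each factor.

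(iii) Any element of $U_c$ is a horizontal element times some $h$ as above. The elements $h^{(j)}$ commute, and they are trivial for $j\ge c$. Let $h_{\rm ev}$ and $h_{\rm odd}$ be their products over even and odd $j\ge0$ respectively.

Apply (ii) to $h_{\rm ev}$, taking $Et\oplus Et^3\oplus\cdots$ as the shifted block. Apply it also to $h_{\rm odd}$, taking $Et^2\oplus Et^4\oplus\cdots$. This shows that $h_{\rm ev}h_{\rm odd}^{-1}$ and $h_{\rm odd}h_{\rm ev}^{-1}h$ are each products of $36$ horizontal elements. Their product is $h$. ∎

### 4.2. A countable group

Put $P=\prod_cU_c$ and $\bar P=P/\bigoplus_cU_c$, with $\psi$ acting coordinatewise. A *horizontal homomorphism* is a map $\chi:(B,+)\to P$ of the form
$$\chi(b)=\big(\exp(\pi_c(b)x_c)\big)_c,$$
where each $x_c$ has degree one. It satisfies $\psi(\chi(b))=\chi(\lambda b)$. By Lemma 4.1, the images of the horizontal homomorphisms generate $P$.

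The group $\bar P$ contains a free group of rank two. To see this, identify a block of $V$ with the free associative algebra $K_c\langle X,Y\rangle$ truncated above degree $c$, and take left multiplication by $1+X$ and $1+Y$. By Magnus's theorem, a non-trivial reduced word in these elements has a non-zero integer coefficient in some positive degree. That coefficient survives for all large $c$, since $\mathrm{char}\,K_c>c$.

**Lemma 4.2.** *There are horizontal homomorphisms $\chi_1,\chi_2,\dots$ whose images in $\bar P$ generate a $\psi$-invariant group $H$ such that $H'=[H,H]$ contains a non-abelian free group and*
$$R(\psi,H')=R(\psi^6,H')=1.$$

*Proof.* Start with finitely many horizontal homomorphisms whose images in $\bar P$ generate a group containing the free group above. For each element $h$ of the countable group generated so far, and each $e\in\{1,6\}$, use (3) to solve $y\psi^e(y)^{-1}=h$ in $\bar P$. Adjoin finitely many horizontal homomorphisms that suffice to express each such $y$.

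Repeating this countably many times gives a group $H$ with $R(\psi,H)=R(\psi^6,H)=1$. We have $\psi(H)=H$ because $\lambda$ is a unit. Since $H$ contains a non-abelian free group, so does $H'$.

The abelian group $H/H'$ is generated by equivariant images of $B$. By (2), the identity $\psi(\psi^6-1)=1$ holds on it. Thus $\psi$ and $\psi^6$ have no non-trivial fixed points on $H/H'$. Consequently, if $y\in H$ and $y\psi^e(y)^{-1}\in H'$, then $y\in H'$. ∎

### 4.3. A finitely generated group

We use an equivariant version of the wreath product embeddings of B. H. and H. Neumann, P. Hall and Wilson; see [Wi].

Let $\omega=e^{\pi\mathrm i/3}$ and $D=\mathbb Z[\omega]$. The element $1-\omega$ is a unit of $D$. Put
$$D_c=D/2^{c+3}D,\qquad W_c=U_c^{D_c}\rtimes D_c,\qquad W=\prod_cW_c,$$
where the additive group $D_c$ acts on functions by translation. Define an automorphism $\Phi$ of each $W_c$, and hence of $W$, by multiplication by $\omega$ on $D_c$ and by
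$$(\Phi f)(\omega z)=\psi(f(z))$$
on functions.

Each $W_c$ is locally finite. Moreover, $\Phi$ has no non-trivial fixed points on it: a fixed element has trivial $D_c$-component, and the values of a fixed function are fixed by $\psi^6$.

For $d\in D$, let $t_d\in W$ be translation by $d$ in every coordinate. For $b\in B$, let $f_b\in W$ have as its $c$-th coordinate the function with value $\chi_j(b)_c$ at $2^j$ for $1\le j\le c$, and value $1$ elsewhere. The map $b\mapsto f_b$ is a homomorphism, and $\Phi^6(f_b)=f_{\lambda^6b}$. Define
$$G=\langle\, t_d,\ \Phi^i(f_b)\ :\ d\in D,\ b\in B,\ 0\le i\le5\,\rangle\le W.$$

The group $G$ is finitely generated, because $D$ and $B$ are, and $\Phi(G)=G$. Its projection to each $W_c$ is finite, so **$G$ is residually finite**.

The normal subgroup $G\cap\bigoplus_cW_c$ is the union of the finite invariant subgroups $G\cap(W_1\times\dots\times W_c)$. By Lemma 2.1(d), it has one twisted class. Let $\bar G$ be the image of $G$ in $\bar W=W/\bigoplus_cW_c$. By Lemma 2.1(c), and because free subgroups lift, it remains to prove that $\bar G$ contains a non-abelian free group and that $R(\Phi,\bar G)=1$.

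Let $M\trianglelefteq\bar G$ be generated by the images of the elements
$$f_{d,i,b}=t_d\,\Phi^i(f_b)\,t_d^{-1}\qquad(d\in D,\ 0\le i\le5,\ b\in B).$$
Then $\bar G/M\cong D$.

Each $f\in M$ has a value $f(z)\in\bar P$ at each $z\in D$, obtained by evaluating all its coordinates at $z$. The value of $f_{d,i,b}$ at $d+\omega^i2^j$ is the image of $\chi_j(\lambda^ib)$, and its value at any other point of $D$ is $1$. So evaluation at any $z$ maps $M$ onto $H$.

For $h\in\bar P$ represented by $(h_c)$, let $\delta_z(h)\in\bar W$ be represented by the functions with value $h_c$ at $z$ and value $1$ elsewhere. Distinct points of $D$ are distinct in $D_c$ for large $c$. Hence the maps $\delta_z$ embed $\bigoplus_{z\in D}\bar P$ in $\bar W$. Put
$$\Delta=\bigoplus_{z\in D}\delta_z(H').$$
This group is normalized by $M$, since
$$f\,\delta_z(h)\,f^{-1}=\delta_z\big(f(z)hf(z)^{-1}\big).\tag{4}$$

**Lemma 4.3.** $[M,M]=\Delta$.

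*Proof.* Let $f=f_{d,i,b}$ and $f'=f_{d',i',b'}$. They commute if $(d,i)=(d',i')$, so assume otherwise. In coordinate $c$, their supports can meet only where
$$\omega^i2^j-\omega^{i'}2^{j'}\equiv d'-d\pmod{2^{c+3}D},\qquad 1\le j,j'\le c.$$
For large $c$ this congruence forces equality in $D$, since $2^{c+1}+|d-d'|<2^{c+3}$. Equality implies $(i,j)\ne(i',j')$, and then the left side has modulus at least $2^{\max(j,j')-1}$. So the equation has only finitely many solutions $(j,j')$.

Thus, in $\bar W$,
$$[f,f']=\prod_z\delta_z\big([f(z),f'(z)]\big)\in\Delta,$$
where the product is over the finitely many corresponding points. This proves $[M,M]\le\Delta$.

Conversely, fix $z\in D$ and $j\ne j'$. Take $i=i'=0$, $d=z-2^j$ and $d'=z-2^{j'}$. A non-zero integer is a difference of two powers of $2$ in at most one way, so $z$ is the only point in the product. Hence
$$\delta_z\big([\chi_j(b),\chi_{j'}(b')]\big)\in[M,M]\qquad\text{for all }b,b'\in B.$$
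The commutators $[\chi_j(b),\chi_{j'}(b')]$ normally generate $H'$ in $H$. By (4), $\delta_z(H')\le[M,M]$. ∎

In particular, $\bar G$ contains a non-abelian free group. By Lemma 2.1(c), it now suffices to show that $\Phi$ has one twisted class on each of $\bar G/M$, $M/\Delta$ and $\Delta$.

On $\bar G/M\cong D$, the map $1-\Phi$ is multiplication by the unit $1-\omega$, so it is surjective.

On the abelian group $M/\Delta$, the map $1-\Phi^6$ sends $f_{d,i,b}$ to $f_{d,i,(1-\lambda^6)b}$. It is surjective by (2). Hence its factor $1-\Phi$ is surjective.

On $\Delta$ we have $\Phi(\delta_z(h))=\delta_{\omega z}(\psi h)$, so we can treat each $\langle\omega\rangle$-orbit in $D$ separately. For the orbit $\{0\}$, use $R(\psi,H')=1$. Every other orbit has six points. Given $h_1,\dots,h_6\in H'$, we must solve
$$y_i=h_i\psi(y_{i-1})\quad(1\le i\le6),\qquad y_6=y_0$$
in $H'$. These equations reduce to $y_0\psi^6(y_0)^{-1}=h_6\psi(h_5)\cdots\psi^5(h_1)$, which is solvable because $R(\psi^6,H')=1$.

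Therefore $R(\Phi,G)=1$, and Theorem C is proved. ∎

## 5. Proof of Theorem D

The example is a central extension of $\mathbb Z^2\wr\mathbb Z$, of the kind introduced by P. Hall [Ha].

Put $\beta(0)=0$, and for $n\ne0$ let $\beta(n)$ be the largest power of $3$ dividing $n$. Let $N$ be generated by elements $x_i,y_i$ $(i\in\mathbb Z)$ and a central element $z$, subject to
$$[x_i,x_j]=[y_i,y_j]=1,\qquad[x_i,y_j]=z^{\beta(i-j)}.$$
Concretely, $N$ consists of triples $(u,v,n)$, where $u$ and $v$ are finitely supported integer sequences and $n\in\mathbb Z$, with product
$$(u,v,n)(u',v',n')=\Big(u+u',\ v+v',\ n+n'+\sum_{i,j}\beta(i-j)u_iv'_j\Big).$$

Let $E=N\rtimes\langle t\rangle$, where $t$ fixes $z$ and shifts indices by one. The group $E$ is solvable. It is generated by $t,x_0,y_0$, since $\beta(1)=1$.

Modulo $3^k$, the function $\beta$ has period $3^k$. So reducing the indices, the coefficients and the exponent of $t$ modulo $3^k$ defines a finite quotient of $E$. These quotients separate points, so $E$ is residually finite.

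Since $\beta(-n)=\beta(n)$, the assignment
$$\varphi(x_i)=y_{-i},\qquad\varphi(y_i)=x_{-i}y_{-i},\qquad\varphi(z)=z^{-1},\qquad\varphi(t)=t^{-1}$$
preserves the relations. It induces bijections on $\langle z\rangle$, on $\bar N=N/\langle z\rangle=\bigoplus_{\mathbb Z}\mathbb Z^2$ and on $E/N$. So it is an automorphism.

**The twisted classes.** Twisted conjugation by an element with $t$-exponent $k$ adds $2k$ to the $t$-exponent. It therefore suffices to count the orbits of $N$ on $Nt^\varepsilon$ for $\varepsilon=0,1$.

On $\bar N$, the square of $t^\varepsilon\varphi$ acts on each summand by $C^2$, where
$$C=\begin{pmatrix}0&1\\1&1\end{pmatrix}.$$
As $C^2-1=C$ is invertible over $\mathbb Z$, the map $1-t^\varepsilon\varphi$ is bijective on $\bar N$. It follows that $R(\varphi,E/\langle z\rangle)=2$. It also follows that every orbit in $Nt^\varepsilon$ meets $\langle z\rangle t^\varepsilon$, and that two elements of $\langle z\rangle t^\varepsilon$ can be twisted conjugate only by a power of $z$. Twisted conjugation by $z$ multiplies by $z^2$. Hence $R(\varphi,E)=4$.

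**The fixed representations.** Let $\rho$ be a finite-dimensional irreducible unitary representation with $\rho\circ\varphi\cong\rho$. Then $\rho(z)$ is a scalar equal to its inverse.

Suppose $\rho(z)=-1$. Then $\rho(x_i)$ commutes with $\rho(y_i)$ and anticommutes with $\rho(y_j)$ for $j\ne i$. So the matrices $\rho(x_i)$ are simultaneous eigenvectors for conjugation by the $\rho(y_j)$, with pairwise distinct characters. They are therefore linearly independent, which is impossible in finite dimension. Hence $\rho$ factors through $E/\langle z\rangle$.

Choose $J$ with $\rho(\varphi(g))=J\rho(g)J^{-1}$ for all $g$. The function $g\mapsto\mathrm{tr}(\rho(g)J)$ is a non-zero matrix coefficient of $\rho$, and it is constant on twisted classes. Non-zero matrix coefficients of inequivalent irreducible representations are linearly independent. So there are at most $R(\varphi,E/\langle z\rangle)=2$ such classes of representations. The two characters that are trivial on $N$ and send $t$ to $\pm1$ show that there are exactly two. ∎
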